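\documentclass[reqno,12pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\D{\mathbb D}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fj{\mathfrak j}\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fm{\mathfrak m}
\def\fn{\mathfrak n}\def\fq{\mathfrak q}\def\fs{\mathfrak s}\def\ft{\mathfrak t}
\def\fv{\mathfrak v}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cM{\mathcal M}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\Ad{\mathrm{Ad}}\def\ad{\mathrm{ad}}\def\End{\mathrm{End}}
\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}\def\nc{\mathrm{nc}}
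\def\PW{\mathrm{PW}}\def\Sol{\mathrm{Sol}}
\def\ba{\mathbf a}\def\bc{\mathbf c}\def\sn{\mathsf n}
\def\ac{\fa^{\circ}_{\C}}

\title{A Paley--Wiener theorem for real spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine the Fourier transforms of the $K$-finite compactly supported smooth functions on a real spherical space $Z=G/H$ with $H$ reductive. They are the meromorphic functions that satisfy two growth conditions and every linear relation that holds between the Eisenstein integrals of $Z$. The growth of the transform in dominant directions controls the support of the function. Theorems of this kind are due to Arthur for groups and to van den Ban and Schlichtkrull for symmetric spaces. Our proof needs no residue calculus and no information about the discrete series.
\end{abstract}
{\small\tableofcontents}

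\section{Introduction}
In this article we prove a Paley--Wiener theorem for real spherical spaces $Z=G/H$. The group $G$ is a real reductive algebraic group, $H$ is a reductive algebraic subgroup, and a minimal parabolic subgroup $P=MAN$ has an open orbit in $Z$. Reductive symmetric spaces are of this kind. So are many spaces that are not symmetric, for instance $\mathrm{SL}(2,\R)^{3}/\mathrm{SL}(2,\R)$ and the Gan--Gross--Prasad spaces $(\mathrm{SO}(p+1,q)\times\mathrm{SO}(p,q))/\mathrm{SO}(p,q)$.

Two basic problems of harmonic analysis on $Z$ are to decompose $L^{2}(Z)$ and to describe the Fourier transforms of test functions. The geometry of real spherical spaces, as developed in \cite{KKS} and \cite{KS}, has led to much progress on the first; see \cite{KKOS}, \cite{DKKS} and \cite{KS2}. To our knowledge no general answer to the second was known beyond symmetric spaces.

\medbreak

To state the results, let $K$ be the maximal compact subgroup attached to a Cartan involution that preserves $H$. Fix a finite dimensional unitary representation $(\tau,V)$ of $K$, with dual $(\tau^{*},V^{*})$. A function $f:Z\to V$ is \emph{$\tau$-spherical} if $f(k\cdot z)=\tau(k)f(z)$. Let $C_{c}^{\infty}(Z:\tau)$ be the space of $\tau$-spherical test functions. Every $K$-finite test function is a component of such a function for some $\tau$.

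Let $\Omega$ be the union of the open $P$-orbits. The local structure theorem attaches to $Z$ a parabolic subgroup $Q\supseteq P$ and a subspace $\fa^{\circ}$ of $\fa=\mathrm{Lie}(A)$. There are non-negative polynomials $\varphi_{1},\dots,\varphi_{r}$ on $Z$, each vanishing exactly outside $\Omega$, with
$$
\varphi_{i}(man\cdot z)=a^{-\mu_{i}}\varphi_{i}(z)
$$
for a basis $\mu_{1},\dots,\mu_{r}$ of $\fa^{\circ}$. We put $\fc=\sum\R_{>0}\mu_{i}$, and $\varphi^{\lambda}=\prod\varphi_{i}^{s_{i}}$ for $\lambda=\sum s_{i}\mu_{i}\in\ac$. Let $\cE$ be the finite dimensional space of functions $\eta:\Omega\to V^{*}$ that are $AN$-invariant and $(K\cap Q)$-equivariant. For $\Re\lambda\in\fc$ we extend $\eta_{\lambda}=\varphi^{\lambda}\eta$ by zero to $Z$. The \emph{Eisenstein integral} and the \emph{Fourier transform} are
\begin{align*}
E(\lambda,\eta)(z)&=\int_{K}\tau^{*}(k)\,\eta_{\lambda}(k^{-1}\cdot z)\,dk,\\
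\cF f(\lambda)(\eta)&=\int_{Z}\langle f,E(\lambda,\eta)\rangle\,dz=\int_{\Omega}\langle f,\eta\rangle\,\varphi^{\lambda}\,dz .
\end{align*}
Thus $\cF f$ is the Mellin transform of the integrals of $f$ over the $N$-orbits in $\Omega$. Both $E$ and $\cF f$ continue meromorphically in $\lambda$. More precisely, there are finitely many real linear forms $\ell_{j}$, depending only on $Z$, such that $\varsigma E$ is entire, where
$$
\varsigma(\lambda)=\prod_{j}\sin\pi\ell_{j}(\lambda).
$$
We write $\omega(\lambda)=\prod_{j}e^{\pi|\Im\ell_{j}(\lambda)|}$ for the size of $\varsigma$ away from its zeros. For an entire function $F$ we put
$$
\|F\|_{T,d}=\sup_{|\Re\lambda|\le T}(1+|\lambda|)^{d}\,\omega(\lambda)^{-1}|F(\lambda)| .
$$
The \emph{Paley--Wiener space} $\PW(Z:\tau)$ consists of the meromorphic functions $F:\ac\to\cE^{*}$ with the following properties.
\begin{enumerate}[(PW1)]
\item $\varsigma F$ is entire and of exponential type.
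\item $\|\varsigma F\|_{T,d}<\infty$ for all $T$ and $d$.
\item For all finite families of points $\lambda_{i}\in\ac$, vectors $\eta_{i}\in\cE$ and constant coefficient differential operators $\partial_{i}$ on $\ac$,
$$
\sum_{i}\partial_{i}\big[\varsigma E(\,\cdot\,,\eta_{i})\big](\lambda_{i})=0\ \text{ on }Z
\quad\Longrightarrow\quad
\sum_{i}\partial_{i}\big[\varsigma F(\,\cdot\,)(\eta_{i})\big](\lambda_{i})=0 .
$$
\end{enumerate}
Condition (PW2) says that, away from its poles, $F$ decays rapidly in imaginary directions. The conditions (PW3) are the analogues of the Arthur--Campoli relations. They include all functional equations of the Eisenstein integrals.

\begin{Thm}\label{Thm PW}
The Fourier transform is a bijection from $C_{c}^{\infty}(Z:\tau)$ onto $\PW(Z:\tau)$. On the functions supported in a given compact set, the seminorms $\|\varsigma\cF f\|_{T,d}$ define the usual topology.
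\end{Thm}

Supports are measured as follows. Let $\fc_{Z}\supseteq\fc$ be the convex cone generated by the weights $\mu$ of all non-zero non-negative polynomials $\varphi$ with $\varphi(man\cdot z)=a^{-\mu}\varphi(z)$. For $\mu\in\fc_{Z}$ the function $\varphi^{\mu}$ extends continuously to $Z$. For a function $h:\fc_{Z}\to\R$ let
$$
Z_{h}=\{z\in Z:\varphi^{\mu}(k\cdot z)\le e^{h(\mu)}\text{ for all }k\in K,\ \mu\in\fc_{Z}\}.
$$
These sets are compact, and every compact set lies in one of them.

\begin{Thm}\label{Thm support}
A function $f\in C_{c}^{\infty}(Z:\tau)$ is supported in $Z_{h}$ if and only if
\begin{equation}\label{eq growth}
\limsup_{s\to+\infty}\ \tfrac1s\log|\cF f(\lambda+s\mu)|\le h(\mu)
\qquad(\mu\in\fc_{Z},\ \Re\lambda\in\fc).
\end{equation}
\end{Thm}

We do not treat non-reductive $H$ or functions that are not $K$-finite. As for groups and symmetric spaces, the relations (PW3) are not listed explicitly.

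From representation theory we quote Arthur's multiplier theorem and Cohn's determinant formula for $c$-functions. From analysis we quote resolution of singularities, the nuclear spectral theorem, and the division theorems of {\L}ojasiewicz and of Ehrenpreis and Palamodov. The structure theory that we need is the theory of adapted points of Kuit and Sayag \cite{KS}.

The main step is to bound $f$ in terms of $\cF f$. We show that generic eigenfunctions on $Z$ are combinations of Eisenstein integrals, with coefficients of polynomial size. The spectral theorem then bounds $pf$ in terms of $\cF f$, where $p$ is an invariant differential operator that kills the non-generic part of the spectrum. To remove $p$, we use that multiplication by a polynomial acts on $\cF f$ as a difference operator. Therefore the commutators of $p$ with polynomials obey the same bound. A suitable iterated commutator has order zero, and it can be divided out.

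\medbreak

The article is organized as follows. \S\ref{S notation} fixes the notation. In \S\ref{S adapted} we find adapted points on the orbit $K\cdot eH$ and use them to bound the rank of a module of covariants. In \S\ref{S Eisenstein} we continue the Eisenstein integrals and derive their difference equations, and in \S\ref{S lower} we bound them from below. \S\ref{S generic} describes the generic eigenfunctions. The main estimate is proved in \S\ref{S estimate}. The two theorems are proved in \S\ref{S PW} and \S\ref{S support}.

\medbreak

We close with some remarks on earlier work. For $G/K$ the Paley--Wiener theorem is due to Helgason and Gangolli; see \cite{He}. For groups it was proved by Campoli \cite{Ca} in rank one and by Arthur \cite{Ar} in general, and Delorme \cite{De2} removed the condition of $K$-finiteness. Van den Ban and Schlichtkrull \cite{BS3} proved it for reductive symmetric spaces by means of their residue calculus. They use normalized Eisenstein integrals, so their growth conditions have a different form from ours. Delorme, Harinck and Sakellaridis \cite{DHS} obtained Paley--Wiener theorems for a class of $p$-adic spherical varieties.

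Eisenstein integrals on real spherical spaces are studied in \cite{KS2}. The idea of killing part of the spectrum by an invariant differential operator comes from \cite{BS2}. The map $\beta$ in \S\ref{S adapted} is modelled on Knop's analysis of the moment map \cite{Kn}. When $Z_{\C}$ is spherical, finiteness statements related to those of \S\ref{S generic} are obtained with $D$-modules in \cite{Li}. Support theorems for symmetric spaces were proved by Helgason \cite{He} and Kuit \cite{Ku}. The use of polynomial moments in \S\ref{S support} goes back to Strichartz's proof in the Euclidean case \cite{St}.

\section{Notation and assumptions}\label{S notation}
Let $\underline G$ be a connected reductive group over $\R$, let $G$ be an open subgroup of $\underline G(\R)$, and let $H=G\cap\underline H(\C)$ for a reductive $\R$-subgroup $\underline H$. We may assume that $H$ is Zariski dense in $\underline H$. Then $Z=G/H$ is closed and Zariski dense in the affine variety $Z_{\C}=G_{\C}/H_{\C}$, and it has an invariant measure. A polynomial on $Z$ is a regular function on $Z_{\C}$. We write $z_{0}=eH$, and $H_{z}$ for the stabilizer of $z$.

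Choose a Cartan involution $\theta$ preserving $H$, with decomposition $\fg=\fk\oplus\fs$. We identify $\fg$ with its dual by an invariant form $\langle\cdot,\cdot\rangle$ for which $-\langle\cdot,\theta\cdot\rangle$ is positive definite. The vector fields of the left regular representation then identify $T_{z}^{*}Z$ with $\fh_{z}^{\perp}$. Put
$$
K_{H}=K\cap H,\qquad \fv=\fs\cap\fh^{\perp}.
$$
By Mostow's theorem, $(k,\xi)\mapsto k\exp(\xi)\cdot z_{0}$ induces a diffeomorphism $K\times_{K_{H}}\fv\to Z$. We take $\fa\subseteq\fs$, write $g\in\kappa(g)\ba(g)N$ for the Iwasawa decomposition, and assume that $P$ has an open orbit in $Z$.

We recall the following from \cite[\S3]{KS}. There is a parabolic subgroup $Q=LN_{Q}\supseteq P$, with $A\subseteq L$, that preserves every open $P$-orbit. A point $z\in\Omega$ is \emph{adapted} if $\fa\cap\fh_{z}^{\perp}$ contains an element with centralizer $\fl$. Each open orbit contains adapted points. The space $\fa_{\fh}=\fa\cap\fh_{z}$ is the same for all adapted $z$, and
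\begin{equation}\label{eq stabilizer}
Q\cap H_{z}=(M\cap H_{z})\exp(\fa_{\fh})L_{\nc}.
\end{equation}
Here $L_{\nc}$ is the connected subgroup whose Lie algebra is the sum of the non-compact simple ideals of $\fl$. We put $\fa^{\circ}=\fa\cap\fa_{\fh}^{\perp}$ and $r=\dim\fa^{\circ}$. If $r=0$, then $Z=K\cdot z_{0}$ and both theorems are trivial, so we assume $r\ge1$. The open $P_{\C}$-orbit $\Omega_{\C}$ is $Q_{\C}$-stable and meets $Z$ in $\Omega$. For adapted $z$ we have $\Omega_{\C}\simeq N_{Q,\C}\times L_{\C}\cdot z$, and $L_{\nc}$ acts trivially on the second factor.

The weights $\mu$ that generate $\fc_{Z}$ are dominant, and they span $\fa^{\circ}$ by \cite[Lemma 3.4, Remark 3.5]{KKS}. Let $\phi$ be an $N$-fixed $A$-eigenvector in the ideal of $Z_{\C}\setminus\Omega_{\C}$. The average of $|\phi|^{2}$ over $M$ is a non-negative semi-invariant with zero set $Z_{\C}\setminus\Omega_{\C}$. Multiplying other semi-invariants by it, we obtain $\varphi_{1},\dots,\varphi_{r}$. The roots of $\fn_{Q}$ are positive on $\fc$, and those of $\fl$ vanish on $\fa^{\circ}$. We call $\lambda$ \emph{sufficiently dominant} if $\Re\lambda\in n\sum\mu_{i}+\fc$ with $n$ large.

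Let $\Gamma\subset\fa^{\circ}$ be the lattice generated by the $A$-weights of the $N$-fixed vectors in $\C[\Omega_{\C}]$. Choose an adapted point $z_{\cO}$ in each open orbit $\cO$. By \eqref{eq stabilizer}, evaluation at these points gives
\begin{equation}\label{eq cE}
\cE\simeq\bigoplus_{\cO}(V^{*})^{K\cap Q\cap H_{z_{\cO}}} .
\end{equation}
The $N$-fixed elements of $\C[\Omega_{\C}]$ separate the points of $M\cdot z_{\cO}$, so they restrict onto all $M$-finite functions on this orbit. Hence, on each $\cO$, the components of any $\eta\in\cE$ are finite sums of functions $\phi\varphi^{-\nu}$, where $\phi\in\C[\Omega_{\C}]$ is $N$-fixed of weight $\nu\in\Gamma$.

Let $\D$ be the algebra of $G$-invariant differential operators on $Z$. The centre $\cZ$ of $U(\fg)$, with Casimir element $\Delta$, acts through $\D$. Let $\ft$ be a Cartan subalgebra of $\fm$, let $\fj=\fa\oplus i\ft$, and let $W$ be the Weyl group of $(\fg_{\C},\fj_{\C})$. Real parts in $\fj_{\C}$ are taken with respect to $\fj$, and $\chi_{\Lambda}$ is the character of $\cZ$ attached to $\Lambda\in\fj_{\C}$. We decompose $\cE=\bigoplus_{\sigma}\cE_{\sigma}$ according to the $\fm$-type of the values. Then $\cZ$ acts on $\varphi^{\lambda}\cE_{\sigma}$ by $\chi_{\Lambda_{\sigma}+\lambda}$, where $\Lambda_{\sigma}\in\fj$ is the highest weight of $\sigma$ plus the half sum of the positive roots.

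We write $(f,\Psi)=\int_{Z}\langle f,\Psi\rangle\,dz$. Differential operators act on $V^{*}$-valued functions as usual, and on $V$-valued functions and distributions by transposition. Thus $(Df,\Psi)=(f,D\Psi)$. On $\tau$- and $\tau^{*}$-spherical functions $\Delta$ agrees with an elliptic operator, so spherical eigendistributions of $\cZ$ are real analytic. Let $\cS$ be the nuclear Fr\'echet space of $\tau$-spherical Schwartz functions, that is, of those $f$ for which $Df$ is bounded for every algebraic differential operator $D$. A \emph{tube} is a set $\{|\Re\lambda|\le T\}$. The constants $C,d,\epsilon>0$ may change from line to line.

\section{Adapted points on the minimal $K$-orbit}\label{S adapted}
In this section we bound the rank of the module of covariants of $K_{H}$ on $\fv$. In \S\ref{S generic} this will bound the number of eigenfunctions on $Z$.

For $\lambda\in\ac$ and $z\in\Omega_{\C}$ let $\xi_{\lambda}(z)=d\log\varphi^{\lambda}(z)$. It is the unique element of $\fh_{z,\C}^{\perp}$ in $\lambda+\fn_{\C}$. At an adapted point it is the element $\lambda+T_{z}^{\perp}(\lambda)$ of \cite[Lemma 3.10]{KS}. Let $J=\C[\fh^{\perp}]^{H}$, viewed as the algebra of invariant polynomials on $T^{*}Z$. As $\xi_{\lambda}$ is $P_{\C}$-equivariant, the formula
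$$
\beta(q)(\lambda)=q\big(\xi_{\lambda}(z)\big)\qquad(q\in J)
$$
does not depend on $z$. It defines a homomorphism $\beta:J\to\C[\fa^{\circ}]$, which on $\C[\fg]^{G}$ is restriction to $\fa^{\circ}$.

\begin{Prop}\label{Prop rank}
Let $\cM_{0}=(\C[\fv]\otimes V)^{K_{H}}$.
\begin{enumerate}[(i)]
\item An element $q\in J$ vanishes on $\fv$ if and only if $\beta(q)=0$.
\item $\C[\fv]^{K_{H}}$ and $\cM_{0}$ are finitely generated modules over $\C[\fg]^{G}$.
\item $\cM_{0}$ is a torsion free $\beta(J)$-module of rank at most $\dim\cE$.
\end{enumerate}
\end{Prop}

The proof needs two lemmas.

\begin{Lemma}\label{Lemma adapted}
Let $\lambda\in\fc$. Every open $P$-orbit $\cO$ contains a point $z=k^{-1}\cdot z_{0}$, with $k\in K$, such that $\lambda\in\fh_{z}^{\perp}$. Such a point is adapted. The $K_{H}$-orbit of $\Ad(k)\lambda\in\fv$ depends only on $\cO$ and $\lambda$. It has codimension $r$, and the stabilizer of $\Ad(k)\lambda$ is $k(K\cap Q\cap H_{z})k^{-1}$.
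\end{Lemma}

\begin{proof}
The set $\cO\cap K\cdot z_{0}$ is non-empty because $G=PK$. The function $\varphi^{\lambda}$ is positive on it and tends to $0$ at its boundary, so it has a maximum at some point $z$. Then $\xi_{\lambda}(z)$ is orthogonal to $\fk$. Since $\fs\cap(\lambda+\fn)=\{\lambda\}$, we get $\lambda=\xi_{\lambda}(z)\in\fh_{z}^{\perp}$. The centralizer of $\lambda$ is $L$. This shows that $z$ is adapted and gives the stabilizer.

Let $z'=k'^{-1}\cdot z_{0}=g\cdot z$, with $g\in P$, be a second such point. Then $\xi_{\lambda}(z')=\lambda$, so $\Ad(g)\lambda=\lambda$. Hence $k'gk^{-1}\in H$ maps $\xi=\Ad(k)\lambda$ to $\Ad(k')\lambda$. Write this element as $k_{1}\exp Y$ with $k_{1}\in K_{H}$ and $Y\in\fh\cap\fs$. From $e^{\ad Y}\xi\in\fs$ we get $\sinh(\ad Y)\xi=0$, so $[Y,\xi]=0$. Thus $\Ad(k_{1})\xi=\Ad(k')\lambda$.

Finally, $\fg=\fq+\fh_{z}$ and \eqref{eq stabilizer} give
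$$
\dim\fh_{z}/(\fl\cap\fh_{z})=\dim\fn_{Q}=\dim\fs/(\fl\cap\fs),
\qquad
\dim(\fl\cap\fs)/(\fl\cap\fs\cap\fh_{z})=r .
$$
Splitting $\fh_{z}/(\fl\cap\fh_{z})$ into its $\theta$-eigenspaces, we find that the orbit has dimension $\dim\fv-r$.
\end{proof}

Let $\fv_{\lambda}$ be the union of these $K_{H}$-orbits, one for each $\cO$.

\begin{Lemma}\label{Lemma real}
Let $\xi\in\fv_{\C}$ have a closed $K_{H,\C}$-orbit. Then its $H_{\C}$-orbit is closed. If there is a $\lambda\in\fc$ with $q(\xi)=\beta(q)(\lambda)$ for all $q\in J$, then $K_{H,\C}\cdot\xi$ meets $\fv_{\lambda}$.
\end{Lemma}

\begin{proof}
Write $\xi^{*}=-\theta\bar\xi$, and let $U\subseteq G_{\C}$ be the compact form containing $K$. We use the theorem of Kempf and Ness \cite{KN}. An $H_{\C}$-orbit in $\fg_{\C}$ is closed if and only if it contains a minimal vector, that is, a $\xi$ with $[\xi,\xi^{*}]\perp\fh$. Its minimal vectors then form one $(U\cap H_{\C})$-orbit. The same holds for $K_{H,\C}$.

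For $\xi\in\fs_{\C}$ we have $[\xi,\xi^{*}]\in\fk_{\C}$, so $\xi$ is minimal for one group if and only if it is minimal for the other. This proves the first assertion, and we may assume that $\xi$ is minimal.

Take $\Ad(k)\lambda\in\fv_{\lambda}$. It is minimal and has the same invariants as $\xi$. Hence $\xi=\Ad(uk)\lambda$ with $u\in U\cap H_{\C}$. It follows that $\xi^{*}=\xi$, which means that $\xi\in\fv$. Elements of $\fs$ that are conjugate under $G_{\C}$ are conjugate under $K$, so $\xi=\Ad(k')\lambda$ with $k'\in K$. Now $k'^{-1}uk\in L_{\C}$, and therefore
$$
k'^{-1}\cdot z_{0}=k'^{-1}u\cdot z_{0}\in L_{\C}k^{-1}\cdot z_{0}\subseteq\Omega_{\C}.
$$
Thus $\xi\in\fv_{\lambda}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop rank}]
The sets $\fv_{\lambda}$ with $\lambda\in\fc$ are disjoint and have codimension $r$. So their union is Zariski dense in $\fv$. On $\fv_{\lambda}$ an element $q\in J$ has the value $\beta(q)(\lambda)$. This proves (i), and shows that $\cM_{0}$ is a torsion free $\beta(J)$-module.

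By Lemma \ref{Lemma real}, the only closed $K_{H,\C}$-orbit in $\fv_{\C}$ on which all homogeneous elements of $J$ of positive degree vanish is $\{0\}$. Hence $\C[\fv]^{K_{H}}$ is finite over $\beta(J)$. As $\C[\fa^{\circ}]$ is finite over $\C[\fg]^{G}$, so is $\beta(J)$. Modules of covariants are finite over the invariants, and (ii) follows.

For (iii), consider $\fv_{\C}\to S=\mathrm{Spec}\,\beta(J)$. The real points of $\fv_{\C}$ are Zariski dense and have closed orbits. So the generic fibre of the quotient map by $K_{H,\C}$ is a single closed orbit. By (ii), the generic fibre over $S$ is a finite union of closed orbits, and it is reduced. By generic flatness, elements of $\cM_{0}$ that are independent over $\beta(J)$ restrict to linearly independent functions on the generic fibre. The image of $\fc$ in $S$ is Zariski dense, so we may take the fibre over some $\lambda\in\fc$. Each orbit in this fibre meets $\fv_{\lambda}$ by Lemma \ref{Lemma real}. By Lemma \ref{Lemma adapted} and \eqref{eq cE}, the equivariant $V$-valued functions on the fibre form a space of dimension at most $\dim\cE$.
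\end{proof}

\section{Eisenstein integrals}\label{S Eisenstein}
In this section we continue the Eisenstein integrals and determine how differential operators and polynomials act on them.

\begin{Prop}\label{Prop continuation}
There are finitely many non-zero real linear forms $\ell_{j}$ on $\fa^{\circ}$, with even integer values on $\Gamma$, such that
$$
\Phi(\lambda,\eta):=\varsigma(\lambda)E(\lambda,\eta)
$$
is entire in $\lambda$ and smooth on $Z$. Locally uniformly on $Z$, each derivative of $\Phi(\lambda,\eta)$ along $Z$ is $O(e^{C|\lambda|})$ on $\ac$, and is $O\big((1+|\lambda|)^{d}\omega(\lambda)\big)$ on each tube.
\end{Prop}

\begin{proof}
The substitution $k\mapsto\kappa(gk)$ gives
\begin{equation}\label{eq Poisson}
E(\lambda,\eta)(g\cdot z_{0})=\int_{K}\ba(gk)^{-\lambda-2\rho}\,\tau^{*}\big(\kappa(gk)\big)\,\eta_{\lambda}(k^{-1}\cdot z_{0})\,dk ,
\end{equation}
where $\rho$ is the half sum of the roots of $\fn$. Let $g$ vary in a compact set. The kernel $\ba(gk)^{-\lambda-2\rho}\tau^{*}(\kappa(gk))$ and its derivatives in $g$ extend holomorphically in $k$ to a fixed complex neighbourhood of $K$, where they are $O(e^{C|\lambda|})$. On a tube their $C^{j}$-norms on $K$ grow polynomially. So it suffices to continue
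$$
I(\lambda)=\varsigma(\lambda)\int_{K}\psi(k)\,\eta_{\lambda}(k^{-1}\cdot z_{0})\,dk
$$
with two bounds. The first is $C(1+|\lambda|)^{d}\omega(\lambda)\|\psi\|_{C^{d}}$ on a tube. The second is $Ce^{C|\lambda|}\sup|\psi|$ for $\psi$ holomorphic on that neighbourhood.

As in \cite{At}, we resolve the singularities of the functions $\varphi_{i}(k^{-1}\cdot z_{0})$. Locally the preimage of an open orbit is a union of orthants. The integral becomes a finite sum of terms
$$
\int_{t_{j}>0}\ \prod_{j}t_{j}^{x_{j}}\;\chi(t)\,u_{\lambda}(t)\,\psi(t)\,dt,\qquad x_{j}=L_{j}(\lambda-\nu).
$$
Here $\nu\in\Gamma$, the linear forms $L_{j}$ are rational on $\Gamma$, and $\chi$ belongs to a partition of unity. The function $u_{\lambda}$ is an analytic function times powers of positive analytic functions, with exponents affine in $\lambda$. For each non-zero $L_{j}$ in each chart, let $\ell_{j}$ be a positive integer multiple that is even on $\Gamma$. Integrate by parts $n$ times in each corresponding variable. This produces the denominators in
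$$
\Big|\frac{\sin\pi\ell_{j}(\lambda)}{(x_{j}+1)\cdots(x_{j}+n)}\Big|\le\frac{C^{n}}{n!}\,e^{\pi|\Im\ell_{j}(\lambda)|}.
$$
The inequality holds because the sine cancels the smallest factor of the denominator. On a tube a fixed $n$ suffices, which gives the continuation and the first bound.

For the second bound take $n$ proportional to $1+|\lambda|$. Choose the partition of unity with $|\partial^{\alpha}\chi|\le(Cn)^{|\alpha|}$ for $|\alpha|\le n\dim K$; see \cite[\S1.4]{Ho2}. By Cauchy's estimates,
$|\partial^{\alpha}(\chi u_{\lambda}\psi)|\le(Cn)^{|\alpha|}e^{C|\lambda|}\sup|\psi|$ for these $\alpha$. Since $n^{n}/n!\le e^{n}$, the bound follows.
\end{proof}

Note that $\varsigma$ is $\Gamma$-periodic. For a compactly supported $\tau$-spherical function or distribution $f$ we put
$$
\hat f(\lambda)(\eta)=\big(f,\Phi(\lambda,\eta)\big),\qquad\text{so that}\qquad\hat f=\varsigma\,\cF f .
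$$

Let $D\in\D$ have order $n$ and principal symbol $q\in J$. On $\Omega$ we have $D(\varphi^{\lambda}\eta)=\varphi^{\lambda}T_{D}(\lambda)\eta$, where $T_{D}(\lambda)\in\End(\cE)$ preserves each $\cE_{\sigma}$. Leibniz's rule shows that $T_{D}$ is a polynomial with
\begin{equation}\label{eq TD}
T_{D}(\lambda)=\beta(q)(\lambda)\,\mathrm{id}+(\text{terms of degree}<n).
\end{equation}
For sufficiently dominant $\lambda$ the function $\eta_{\lambda}$ is of class $C^{n}$ on $Z$. By continuation,
\begin{equation}\label{eq DPhi}
D\,\Phi(\lambda,\eta)=\Phi\big(\lambda,T_{D}(\lambda)\eta\big)\qquad(\lambda\in\ac).
\end{equation}

\begin{Lemma}\label{Lemma difference}
Let $\cO$ be an open orbit and let $\psi\in\C[\Omega_{\C}]\otimes V^{*}$. There are a polynomial $b\ne0$, finitely many $\nu\in\Gamma$ and polynomial maps $B_{\nu}:\ac\to\cE$ such that
$$
b(\lambda)\int_{\cO}\langle f,\psi\rangle\varphi^{\lambda}\,dz=\sum_{\nu}\cF f(\lambda+\nu)\big(B_{\nu}(\lambda)\big)
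$$
for all $f\in C_{c}^{\infty}(Z:\tau)$ and all sufficiently dominant $\lambda$.
\end{Lemma}

\begin{proof}
Consider the $\fg$-module $\cV=\C(\lambda)\otimes\C[\Omega_{\C}]\varphi^{\lambda}$ over the field $\C(\lambda)$ of rational functions on $\ac$. It is locally $\fq$-finite, $\fn_{Q}$ acts locally nilpotently, and $\fl$ acts semisimply. So its finitely generated submodules have finite filtrations with highest weight quotients, and $\cV$ is the sum of the generalized eigenspaces of $\Delta$. In any subquotient, $\Delta$ acts on an $\fl$-isotypic $\fn_{Q}$-fixed vector of $\fa^{\circ}$-weight $\lambda+\nu$ by
\begin{equation}\label{eq Casimir}
\langle\lambda,\lambda+2\nu+2\rho_{Q}\rangle+\text{constant},
\end{equation}
where $\rho_{Q}$ is the half sum of the roots of $\fn_{Q}$. This eigenvalue determines $\nu\in\fa^{\circ}$.

We claim that $\cV$ is generated by $\cV^{\fn_{Q}}$. Otherwise the quotient by the submodule generated contains a non-zero $\fl$-isotypic $\fn_{Q}$-fixed vector. Lift it to a generalized eigenvector $v$ of $\Delta$ of the same weight. Then $\fn_{Q}v\neq0$, so $U(\fn_{Q})\fn_{Q}v$ contains a non-zero $\fn_{Q}$-fixed vector with the same eigenvalue. We can take it to be $\fl$-isotypic. Its $\fa^{\circ}$-weight is different from that of $v$, since the roots of $\fn_{Q}$ are positive on $\fc$. This contradicts \eqref{eq Casimir}.

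As $\fg=\fk+\fq$, we conclude that $\cV=U(\fk)\cV^{\fn_{Q}}$. Hence, for some $b\ne0$, the function $b(\lambda)\psi\varphi^{\lambda}$ is a combination with polynomial coefficients of terms $u(\phi\varphi^{\lambda})\otimes v$. Here $u\in U(\fk)$, $v\in V^{*}$, and $\phi\in\C[\Omega_{\C}]$ is $N$-fixed of some weight $\nu$. For sufficiently dominant $\lambda$ we can integrate by parts on $\cO$ without boundary terms. Since $f$ is $\tau$-spherical, this removes $u$ and only changes $v$. Finally, the average of $1_{\cO}\phi\varphi^{-\nu}\otimes v$ over $K\cap Q$ lies in $\cE$, and averaging does not change the integral.
\end{proof}

Let $w$ be a $K$-invariant polynomial on $Z$. Applying the lemma to the terms of $w\eta$, we obtain an identity
\begin{equation}\label{eq difference}
b(\lambda)\,w\,E(\lambda,\eta)=\sum_{\nu}E\big(\lambda+\nu,B_{\nu}(\lambda)\eta\big),
\end{equation}
with $b\neq0$ and with polynomial maps $B_{\nu}:\ac\to\End(\cE)$. By periodicity it also holds for $\Phi$.

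\begin{Cor}\label{Cor into}
\begin{enumerate}[(i)]
\item $\cF$ maps $C_{c}^{\infty}(Z:\tau)$ into $\PW(Z:\tau)$. The seminorms $\|\hat f\|_{T,d}$ are continuous on the functions supported in a given compact set.
\item If $A$ is an element of $\D$ or multiplication by a $K$-invariant polynomial, then for all $T,d$ there are $T',d',C$ with $\|\widehat{Af}\|_{T,d}\le C\|\hat f\|_{T',d'}$.
\end{enumerate}
\end{Cor}

\begin{proof}
Condition (PW3) is clear, and (PW1) follows from Proposition \ref{Prop continuation}. On a tube, the eigenvalue of $\Delta$ on $\Phi(\lambda,\cE_{\sigma})$ grows like $|\lambda|^{2}$. Applying the polynomial bound of Proposition \ref{Prop continuation} to the functions $\Delta^{n}f$ gives (PW2) and the continuity.

For $A\in\D$, part (ii) follows from \eqref{eq DPhi}. For a polynomial it follows from \eqref{eq difference} and Malgrange's inequality
$|F(\lambda)|\le C_{b}\sup_{|\lambda'-\lambda|\le1}|b(\lambda')F(\lambda')|$, which holds for all entire $F$.
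\end{proof}

\section{A lower bound for Eisenstein integrals}\label{S lower}
In this section we show that $\eta$ can be recovered from $\Phi(\lambda,\eta)$ with a loss that is polynomial in $\lambda$. For a continuous seminorm $\sn$ on $\cS$ and a $\tau^{*}$-spherical function $\Psi$ put
$$
\sn^{*}(\Psi)=\sup\{|(f,\Psi)|:f\in C_{c}^{\infty}(Z:\tau),\ \sn(f)\le1\}\in[0,\infty].
$$

\begin{Prop}\label{Prop lower}
For every tube there is a polynomial $q\ne0$ on $\ac$ with the following property. For each continuous seminorm $\sn$ there are $C$ and $d$ such that, for $\lambda$ in the tube,
$$
|q(\lambda)|\,\omega(\lambda)\,|\eta|\le C(1+|\lambda|)^{d}\,\sn^{*}\big(\Phi(\lambda,\eta)\big).
$$
In particular, $\Phi(\lambda,\cdot\,)$ is injective if $\lambda$ is in the tube and $q(\lambda)\ne0$.
\end{Prop}

We begin with a version of Langlands' lemma that is uniform in $\Im\lambda$. Put
$$
\bc(\lambda)=\int_{\overline N_{Q}}\tau^{*}\big(\kappa(\bar n)\big)\,\ba(\bar n)^{-\lambda-2\rho_{Q}}\,d\bar n .
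$$
By the Gindikin--Karpelevich factorization, $\bc(\lambda)$ is a product of $c$-functions of rank one. The determinant of each factor is a constant times a product of quotients $\Gamma(x-a)/\Gamma(x-b)$ of gamma functions, where $x$ is a positive multiple of $\langle\lambda,\alpha\rangle$ for a root $\alpha$ of $\fn_{Q}$; see \cite{Co} and \cite{VW}. Let $\mathcal K$ be a compact set of sufficiently dominant real parameters. For $\Re\lambda\in\mathcal K$ the operator $\bc(\lambda)$ is bounded, so Stirling's formula gives
\begin{equation}\label{eq c inverse}
\|\bc(\lambda)^{-1}\|\le C(1+|\lambda|)^{d}.
\end{equation}

\begin{Lemma}\label{Lemma asymptotics}
Let $X\in\fc$, $a_{t}=\exp(-tX)$ and $z\in\Omega$. For $\Re\lambda$ in a compact subset of $\fc$ and $t\ge0$,
$$
\big|e^{-t\langle\lambda,X\rangle}E(\lambda,\eta)(a_{t}\cdot z)-\bc(\lambda)\eta_{\lambda}(z)\big|\le C(1+|\lambda|)e^{-\epsilon t}|\eta| .
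$$
\end{Lemma}

\begin{proof}
Put $\bar n_{t}=a_{t}^{-1}\bar na_{t}$. Rewriting the integral over $K/(K\cap Q)$ as an integral over $\overline N_{Q}$, we get
$$
e^{-t\langle\lambda,X\rangle}E(\lambda,\eta)(a_{t}\cdot z)=\int_{\overline N_{Q}}\tau^{*}\big(\kappa(\bar n)\big)\,\ba(\bar n)^{-\lambda-2\rho_{Q}}\,\eta_{\lambda}(\bar n_{t}^{-1}\cdot z)\,d\bar n .
$$
We have $|\eta_{\lambda}(\bar n_{t}^{-1}\cdot z)|\le C\ba(\bar n_{t})^{\Re\lambda}|\eta|\le C\ba(\bar n)^{\Re\lambda}|\eta|$. So this integrand and that of $\bc(\lambda)\eta_{\lambda}(z)$ are dominated by $C\ba(\bar n)^{-2\rho_{Q}}|\eta|$. The integral of $\ba(\bar n)^{-2\rho_{Q}}$ over $|\log\bar n|>x$ is $O(x^{-\epsilon})$. Take $x=e^{\epsilon't}$ with $\epsilon'$ small. On the remaining set $\bar n_{t}$ is exponentially close to $e$, and near $z$ the first derivatives of $\eta_{\lambda}$ are $O((1+|\lambda|)|\eta|)$.
\end{proof}

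\begin{proof}[Proof of Proposition \ref{Prop lower}]
\emph{Step 1.} We show that, for $\Re\lambda\in\mathcal K$,
\begin{equation}\label{eq lower dominant}
|\eta|\le C(1+|\lambda|)^{d}\,\sn^{*}\big(E(\lambda,\eta)\big).
\end{equation}
In Lemma \ref{Lemma asymptotics} let $e^{t}$ be a large power of $2+|\lambda|$. By \eqref{eq cE} and \eqref{eq c inverse}, at one of the points $z=a_{t}\cdot z_{\cO}$ we have $|E(\lambda,\eta)(z)|\ge\epsilon(1+|\lambda|)^{-d}|\eta|$. By \eqref{eq Poisson}, the first derivatives of $g\mapsto E(\lambda,\eta)(g\cdot z)$ near $e$ are at most a power of $2+|\lambda|$ times $|\eta|$. Take a bump function of mass one on $G$, centred at $e$, whose width is a sufficiently negative power of $2+|\lambda|$. Push it forward to $Z$ by $g\mapsto g\cdot z$, multiply by a unit vector of $V$, and average over $K$. This gives $f\in C_{c}^{\infty}(Z:\tau)$ with $\sn(f)$ polynomially bounded. For a suitable unit vector, $|(f,E(\lambda,\eta))|\ge\frac12|E(\lambda,\eta)(z)|$. This proves \eqref{eq lower dominant}.

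\emph{Step 2.} We move the given tube into the dominant range. Let $\mu=n\sum\mu_{i}$, with $n$ so large that $\lambda+\mu$ is sufficiently dominant for all $\lambda$ in the tube. Let $w$ be the average over $K$ of the polynomial $\varphi^{\mu}$, and consider \eqref{eq difference}. Choose $X\in\fc$ on which $\mu$ and the weights $\nu$ that occur take distinct values. By Lemma \ref{Lemma asymptotics} for trivial $\tau$, the function $e^{-t\langle\mu,X\rangle}w(a_{t}\cdot z)$ has a positive limit $w_{\infty}(z)$ for each $z\in\Omega$.

Evaluate \eqref{eq difference} at $a_{t}\cdot z$, for sufficiently dominant $\lambda$, and let $t\to\infty$. Among the $\nu$ with $B_{\nu}\neq0$, take the one that is largest on $X$. Lemma \ref{Lemma asymptotics} and \eqref{eq c inverse} show that $\langle\nu,X\rangle\le\langle\mu,X\rangle$. Comparing leading terms then gives
$$
b(\lambda)\,w_{\infty}(z)\,\bc(\lambda)\eta_{\lambda}(z)=\bc(\lambda+\mu)\big(B_{\mu}(\lambda)\eta\big)_{\lambda+\mu}(z)\qquad(z\in\Omega).
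$$
Hence $\det B_{\mu}\ne0$. The eigenvalues of $\Delta$ on $E(\lambda+\nu,\cE_{\sigma})$ have the form \eqref{eq Casimir}, so different $\nu$ give different polynomials in $\lambda$. We apply to \eqref{eq difference} the product of the operators $\Delta-(\text{eigenvalue})$ over all $\sigma$ and all $\nu\ne\mu$. This yields
$$
A(\lambda)\,\Phi(\lambda,\eta)=\varsigma(\lambda)\,E\big(\lambda+\mu,B(\lambda)\eta\big),\qquad\det B\ne0 .
$$
Here $A(\lambda)$ is a $K$-invariant algebraic differential operator, and both $A$ and $B$ are polynomial in $\lambda$. By continuation the identity holds on the tube.

There is a continuous seminorm $\sn_{1}$ with $\sn(A(\lambda)f)\le(1+|\lambda|)^{d}\sn_{1}(f)$. By \eqref{eq lower dominant} for $\sn_{1}$ and Cramer's rule,
$$
|\varsigma(\lambda)\det B(\lambda)|\,|\eta|\le C(1+|\lambda|)^{d}\,\sn^{*}\big(\Phi(\lambda,\eta)\big).
$$
Let $q_{0}$ be the product of the forms $\ell_{j}-i$, over all $j$ and all integers $i$ in a large interval. On the tube, $|q_{0}|\,\omega\le C(1+|\lambda|)^{d}|\varsigma|$. We take $q=q_{0}\det B$.
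\end{proof}

\section{Generic eigenfunctions}\label{S generic}
In this section we show that generic eigenfunctions are combinations of Eisenstein integrals, and that the decomposition is algebraic in the eigenvalue.

Choose homogeneous $p_{1},\dots,p_{r}\in\C[\fg]^{G}$, of a common degree $l$, whose only common zero in $\ac$ is $0$. Let $D_{i}\in\cZ$ have symbol $p_{i}$, and put $R=\C[D_{1},\dots,D_{r}]$. We regard $R$ as the ring of polynomials on $\C^{r}$. The maps
$$
\pi_{\sigma}:\ac\to\C^{r},\qquad\lambda\mapsto\big(\chi_{\Lambda_{\sigma}+\lambda}(D_{i})\big)_{i}
$$
have leading part $(p_{1},\dots,p_{r})$. So they are finite, and $1+|\pi_{\sigma}(\lambda)|$ is comparable to $(1+|\lambda|)^{l}$.

Let $\cM$ be the $\D$-module of $\tau$-spherical distributions supported on $K\cdot z_{0}$. For $c\in\C^{r}$ let $\Sol(c)$ be the space of linear forms on $\cM$ on which $D_{i}$ acts by $c_{i}$ for each $i$. An analytic $\tau^{*}$-spherical function is determined by its pairings with $\cM$. Thus we may regard the $\tau^{*}$-spherical solutions of $D_{i}\Psi=c_{i}\Psi$ as elements of $\Sol(c)$.

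\begin{Prop}\label{Prop generic}
The $R$-module $\cM$ is finitely generated and torsion free. Moreover, there are
\begin{itemize}
\item an irreducible affine variety $Y$ with a finite surjective map $c:Y\to\C^{r}$,
\item finitely many types $\sigma_{j}$ and regular maps $\lambda_{j}:Y\to\ac$ with $\pi_{\sigma_{j}}\circ\lambda_{j}=c$,
\item elements $\Pi_{j}\in\C[Y]\otimes\D$ and a non-zero $p_{0}\in R$,
\end{itemize}
such that the following hold whenever $p_{0}(c(y))\ne0$.
\begin{enumerate}[(i)]
\item The operators $\Pi_{j}(y)/p_{0}(c(y))$ are the projections of a direct sum decomposition $\Sol(c(y))=\bigoplus_{j}S_{j}(y)$.
\item $S_{j}(y)$ contains $\Phi(\lambda_{j}(y),\cE_{\sigma_{j}})$ and has the same dimension as $\cE_{\sigma_{j}}$. The algebra $\cZ$ acts on it by $\chi_{\Lambda_{\sigma_{j}}+\lambda_{j}(y)}$.
\end{enumerate}
Finally, $\Sol(c)$ is spanned by Eisenstein integrals for all $c$ in a non-empty open subset of $\C^{r}$.
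\end{Prop}

\begin{proof}
Filter $\cM$ by the order transversal to $K\cdot z_{0}$. The associated graded module is $\cM_{0}$, and an operator acts on it by the restriction of its symbol to $\fv$, up to sign. Let $e$ be the degree of the fraction field of $\beta(J)$ over $\C(p_{1},\dots,p_{r})$. By Proposition \ref{Prop rank}, $\cM_{0}$ is finitely generated and torsion free over $\C[p_{1},\dots,p_{r}]$, of rank at most $e\dim\cE$. The same then holds for $\cM$ over $R$. Hence
\begin{equation}\label{eq dim Sol}
\dim\Sol(c)\le e\dim\cE
\end{equation}
for $c$ outside an algebraic hypersurface. We now construct this many Eisenstein integrals.

Choose $q\in J$ such that $\beta(q)$ generates that field extension. Choose a generic $c^{0}\in\C^{r}$, and points $\lambda^{1},\dots,\lambda^{e}\in\ac$ with $p_{k}(\lambda^{i})=c^{0}_{k}$ for all $k$, at which $\beta(q)$ takes distinct values. By genericity, $(p_{1},\dots,p_{r})$ is unramified at each $\lambda^{i}$, and no root of $\fn_{Q}$ vanishes there. Let $t$ be large. For each pair $j=(i,\sigma)$ put $\sigma_{j}=\sigma$. The implicit function theorem gives a holomorphic solution $\lambda_{j}(c)$ of $\pi_{\sigma}(\lambda)=c$ near $c=t^{l}c^{0}$, with $t^{-1}\lambda_{j}(t^{l}c^{0})\to\lambda^{i}$ as $t\to\infty$.

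Let $q=\sum q_{n}$ be the decomposition into homogeneous parts. Let $D^{(n)}\in\D$ have symbol $q_{n}$, and put $D(t)=\sum t^{-n}D^{(n)}$. By \eqref{eq TD}, the eigenvalues of $T_{D(t)}(\lambda_{j}(t^{l}c^{0}))$ tend to $\beta(q)(\lambda^{i})$. So for large $t$ the operator $D(t)$ separates pairs $j$ with different $i$.

Pairs $(i,\sigma)$ and $(i,\sigma')$ with $\sigma\ne\sigma'$ are separated by $\cZ$. Indeed, suppose that some $s\in W$ maps $\Lambda_{\sigma}+\lambda_{(i,\sigma)}$ to $\Lambda_{\sigma'}+\lambda_{(i,\sigma')}$ at $c=t^{l}c^{0}$, for arbitrarily large $t$. Then $s$ fixes $\lambda^{i}$, so it lies in the Weyl group of $\fl_{\C}$. Both parameters are strictly dominant for $\fl_{\C}$, so $s=1$. Comparing components in $i\ft$ gives $\sigma=\sigma'$.

We fix a large $t$. We can now choose $D_{*}\in D(t)+\cZ$ such that the characteristic polynomials $P_{j}$ of $T_{D_{*}}(\lambda_{j}(c))$ on $\cE_{\sigma_{j}}$ are pairwise coprime for $c$ near $t^{l}c^{0}$. For generic such $c$, the maps $\Phi(\lambda_{j}(c),\cdot\,)$ are injective by Proposition \ref{Prop lower}. The subspaces $\Phi(\lambda_{j}(c),\cE_{\sigma_{j}})$ of $\Sol(c)$ are independent, and their dimensions add up to $e\dim\cE$. By \eqref{eq dim Sol} they span $\Sol(c)$. This proves the last assertion.

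The functions $\lambda_{j}(c)$ are algebraic. Let $Y$ be the Zariski closure of the graph of $c\mapsto(\lambda_{j}(c))_{j}$. It is irreducible and finite over $\C^{r}$, and the $P_{j}$ have coefficients in $\C[Y]$. Consider the vector space $\cM\otimes_{R}\C(Y)$. On it, $D_{*}$ has characteristic polynomial $\prod_{j}P_{j}$, and $\cZ$ acts on the kernel of $P_{j}(D_{*})$ by $\chi_{\Lambda_{\sigma_{j}}+\lambda_{j}}$. These statements hold because they are algebraic and we have just verified them on a Zariski dense subset of $Y$. The $P_{j}$ are coprime, so the projections onto their kernels are polynomials in $D_{*}$ over $\C(Y)$. As $\C[Y]$ is integral over $R$, each of its non-zero elements divides a non-zero element of $R$. So we can clear all denominators with one $p_{0}\in R$. We may also assume that $\cM$ is free, and the $P_{j}$ are coprime, where $p_{0}\neq0$. Now (i) and (ii) follow.
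\end{proof}

\section{The main estimate}\label{S estimate}
In this section we bound a function in terms of its Fourier transform.

\begin{Prop}\label{Prop estimate}
For every compact set $\Sigma\subseteq Z$ and every $n$ there are $T,d,C$ such that
$$
\|f\|_{C^{n}}\le C\|\hat f\|_{T,d}
$$
for all $f\in C_{c}^{\infty}(Z:\tau)$ supported in $\Sigma$.
\end{Prop}

\begin{Lemma}\label{Lemma L2}
There are a non-zero $p\in R$ and $T,d,C$ such that $\|pf\|_{L^{2}}\le C\|\hat f\|_{T,d}$ for all $f\in C_{c}^{\infty}(Z:\tau)$.
\end{Lemma}

\begin{proof}
We apply the Gelfand--Kostyuchenko theorem to the nuclear space $\cS$ and a direct integral decomposition of $L^{2}(Z)$; see \cite[\S1]{Be}. It gives a continuous seminorm $\sn$ on $\cS$, a measure space $(I,m)$ and $\tau^{*}$-spherical eigenfunctions $\Psi_{x}$ of $\cZ$, indexed by $x\in I$, such that
\begin{equation}\label{eq spectral}
\|f\|_{L^{2}}^{2}=\int_{I}|(f,\Psi_{x})|^{2}\,dm(x),\qquad\int_{I}\sn^{*}(\Psi_{x})^{2}\,dm(x)<\infty .
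\end{equation}
The eigenvalue of $\Psi_{x}$ is the infinitesimal character $\chi_{\Lambda}$ of an irreducible unitary representation that has a $K$-type in a fixed finite set. For such representations $\Re\Lambda$ is bounded. So all $\lambda\in\ac$ with $\Lambda_{\sigma}+\lambda\in W\Lambda$, for some $\sigma$ and some such $\Lambda$, lie in one tube $|\Re\lambda|\le T$. Let $q$ be the polynomial of Proposition \ref{Prop lower} for this tube. Choose a non-zero $p\in R$ that is divisible in $\C[Y]$ by $p_{0}\prod_{j}q\circ\lambda_{j}$. In view of \eqref{eq spectral} it suffices to prove
\begin{equation}\label{eq pointwise}
|(pf,\Psi)|\le C\,\sn^{*}(\Psi)\,\|\hat f\|_{T,d}
\end{equation}
for $\Psi=\Psi_{x}$, with $C$ and $d$ independent of $x$.

Let $c=(\chi_{\Lambda}(D_{i}))_{i}$. If $p(c)=0$, the left side of \eqref{eq pointwise} vanishes. Otherwise choose $y\in Y$ above $c$ and put $\Psi^{j}=\Pi_{j}(y)\Psi$. By Proposition \ref{Prop generic}, $p_{0}(c)\Psi=\sum_{j}\Psi^{j}$. Regular functions on $Y$ are bounded at $y$ by a power of $2+|\Lambda|$, because $Y$ is finite over $\C^{r}$. So there is a fixed continuous seminorm $\sn_{1}$ with
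$\sn_{1}^{*}(\Psi^{j})\le C(1+|\Lambda|)^{d}\sn^{*}(\Psi)$.

Suppose that $\Psi^{j}\ne0$, and write $\lambda=\lambda_{j}(y)$. Then $\Lambda_{\sigma_{j}}+\lambda\in W\Lambda$. Hence $\lambda$ lies in the tube and $1+|\lambda|$ is comparable to $1+|\Lambda|$. Moreover $q(\lambda)\ne0$, so $\Phi(\lambda,\cdot\,)$ is injective. Comparing dimensions, it maps $\cE_{\sigma_{j}}$ onto $S_{j}(y)$. Thus $\Psi^{j}=\Phi(\lambda,\eta)$ for some $\eta$, and Proposition \ref{Prop lower} gives
$$
|q(\lambda)|\,|(f,\Psi^{j})|\le|q(\lambda)|\,|\eta|\,|\hat f(\lambda)|\le C(1+|\lambda|)^{d}\,\omega(\lambda)^{-1}|\hat f(\lambda)|\,\sn^{*}(\Psi).
$$
Multiply by the value at $y$ of the regular function $p/(p_{0}\cdot q\circ\lambda_{j})$ and sum over $j$. This proves \eqref{eq pointwise}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop estimate}]
We may assume that $\Sigma$ is $K$-stable. All functions below are supported in $\Sigma$. Apply Lemma \ref{Lemma L2} to the functions $\Delta^{i}f$. By ellipticity and Corollary \ref{Cor into}(ii), each $C^{n}$-norm of $pf$ is bounded by some $C\|\hat f\|_{T,d}$. By the same corollary this remains true if $pf$ is replaced by $w^{i}p(w^{j}f)$, where $w$ is a $K$-invariant polynomial.

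Let $p_{\mathrm{top}}$ be the top homogeneous part of $p$, and let $s=p_{\mathrm{top}}(p_{1},\dots,p_{r})\in\C[\fg]^{G}$, of degree $k$. Then $p$ is a differential operator of order $k$ with principal symbol $s$. The $k$-fold commutator of $p$ with $w$ is a multiplication operator:
$$
\sum_{i=0}^{k}(-1)^{i}\binom ki w^{i}\,p\,(w^{k-i}f)=\pm k!\,\psi f,\qquad\psi=s(dw).
$$
So each $C^{n}$-norm of $\psi f$ is bounded by some $C\|\hat f\|_{T,d}$.

We can choose $w$ with $\psi\ne0$. Indeed, $s$ is non-zero on $\fa^{\circ}$, so by Proposition \ref{Prop rank}(i) there is a $\xi\in\fv$ with $s(\xi)\ne0$. Define a smooth $K$-invariant function by $w_{0}(g\exp(\xi')\cdot z_{0})=\frac12|\xi'|^{2}$ for $g\in K$ and $\xi'\in\fv$. Its differential at $\exp(t\xi)\cdot z_{0}$ is $\pm t\xi+O(t^{2})$, so $s(dw_{0})\neq0$ there for small $t\ne0$. Approximate $w_{0}$ by a polynomial in the $C^{1}$-sense on a large compact set, and average over $K$.

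The polynomial $\psi$ is $K$-invariant and non-zero, so it does not vanish identically on any component of $Z$. By {\L}ojasiewicz's division theorem \cite{Lo}, multiplication by $\psi$ is a topological embedding of $C^{\infty}(Z)$ into itself. Hence $\|f\|_{C^{n}}\le C\|\psi f\|_{C^{n'}}$ for some $n'$, and the proposition follows.
\end{proof}

\section{The Paley--Wiener theorem}\label{S PW}
In this section we prove Theorem \ref{Thm PW}. By Corollary \ref{Cor into} and Proposition \ref{Prop estimate}, only surjectivity remains. We first express a function in the Paley--Wiener space through finitely many distributions. Fix generators $u_{1},\dots,u_{m}$ of the $R$-module $\cM$.

\begin{Lemma}\label{Lemma division}
Let $F$ satisfy (PW1) and (PW3). There are $W$-invariant entire functions $F_{1},\dots,F_{m}$ of exponential type on $\fj_{\C}$ such that
$$
\varsigma(\lambda)F(\lambda)(\eta)=\sum_{j}F_{j}(\Lambda_{\sigma}+\lambda)\,\hat u_{j}(\lambda)(\eta)\qquad(\eta\in\cE_{\sigma}).
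$$
\end{Lemma}

\begin{proof}
Let $\cG$ be the direct sum, over $\sigma$, of the direct images under $\pi_{\sigma}$ of the sheaves of holomorphic $\cE_{\sigma}^{*}$-valued functions. It is a coherent analytic sheaf on $\C^{r}$, and $\varsigma F$ is a global section. Let $\cM^{\mathrm{an}}$ be the analytic sheaf defined by $\cM$. The map $u\mapsto\hat u$ induces a morphism $\cM^{\mathrm{an}}\to\cG$. By Proposition \ref{Prop generic} it is injective on the fibres over a non-empty open set. It is therefore injective, since $\cM^{\mathrm{an}}$ is torsion free.

Let $\mathfrak I$ be the maximal ideal of a point $c\in\C^{r}$. A linear form on $\cG_{c}/\mathfrak I^{i}\cG_{c}$ is a finite sum of derivatives as in (PW3). If it kills all $\hat u$, then the corresponding sum of derivatives of Eisenstein integrals is an analytic function orthogonal to $\cM$. That function is zero, and so the form kills $\varsigma F$. Thus $\varsigma F$ lies in $\cM^{\mathrm{an}}_{c}+\mathfrak I^{i}\cG_{c}$ for every $i$. By Krull's intersection theorem it lies in $\cM^{\mathrm{an}}_{c}$. So $\varsigma F$ is the image of a global section $\zeta$ of $\cM^{\mathrm{an}}$.

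Let $\cP$ be the algebra of entire functions on $\C^{r}$ that are $O(\exp(C|c|^{1/l}))$ for some $C$. Let $n$ be the rank of $\cM$, and embed $\cM$ in $R^{n}$. We claim that $\zeta\in\cP^{n}$. For a polynomial $g$ and $\eta\in\cE_{\sigma}$ consider the trace
$$
F'\longmapsto\Big(c\mapsto\sum_{\pi_{\sigma}(\lambda)=c}g(\lambda)F'(\lambda)(\eta)\Big),
$$
where points are counted with multiplicity. It is a morphism from $\cG$ to the structure sheaf, and it sends functions of exponential type into $\cP$. At an unramified point these traces span all evaluation functionals. So we can find traces $t_{1},\dots,t_{n}$ and elements $v_{1},\dots,v_{n}\in\cM$ with $\delta=\det(t_{i}(\hat v_{j}))\neq0$. By Proposition \ref{Prop continuation}, all $t_{i}(\hat v_{j})$ lie in $\cP$. So do all $t_{i}(\varsigma F)$, by (PW1). Cramer's rule now shows that $\delta\zeta\in\cP^{n}$.

Consider balls of radius $x\ge1$ about a point where $\delta\ne0$. By subharmonicity the mean of $|\log|\delta||$ over such a ball is $O(x^{1/l})$. Hence so is the mean of $\log^{+}|\zeta|$. Since $\log^{+}|\zeta|$ is subharmonic, the claim follows.

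Let $U$ be the polynomial matrix with columns $u_{j}\in R^{n}$. By Cartan's Theorem B, $\zeta=Uv'$ with $v'$ entire. We use the Ehrenpreis--Palamodov division theorem in the form of \cite[Theorem 7.6.11]{Ho1}. It says that if $\phi$ is plurisubharmonic with bounded oscillation on unit balls, then $Uv'=Uv$ for an entire $v$ with
$$
\int|v|^{2}e^{-\phi}(1+|c|^{2})^{-d}\le C\int|Uv'|^{2}e^{-\phi}.
$$
Take $\phi=C|c|^{1/l}$ with $C$ large. Then $v\in\cP^{m}$, and we put $F_{j}(\Lambda)=v_{j}(\chi_{\Lambda}(D_{1}),\dots,\chi_{\Lambda}(D_{r}))$.
\end{proof}

We need the following consequence of Arthur's theorems \cite[\S III.4]{Ar}; see also \cite{De1}. Let $\gamma\in C_{c}^{\infty}(\fj)^{W}$ be supported in the ball of radius $x$, and put $\hat\gamma(\Lambda)=\int_{\fj}\gamma(X)e^{\langle\Lambda,X\rangle}\,dX$. Then there is a function $\phi_{\gamma}\in C_{c}^{\infty}(G)$, invariant under conjugation by $K$ and supported in $K\exp\{X\in\fa:|X|\le x\}K$, with the following property. In each minimal principal series representation with infinitesimal character $\chi_{\Lambda}$, it acts on the $K$-types of $\tau$ and $\tau^{*}$ by the scalar $\hat\gamma(\Lambda)$.

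The components of $E(\lambda,\eta)$ are generalized matrix coefficients of such representations. For $u\in\cM$, let $u_{\gamma}\in C_{c}^{\infty}(Z:\tau)$ be defined by $(u_{\gamma},\Psi)=(u,\phi_{\gamma}*\Psi)$. Then
\begin{equation}\label{eq multiplier}
\hat u_{\gamma}(\lambda)(\eta)=\hat\gamma(\Lambda_{\sigma}+\lambda)\,\hat u(\lambda)(\eta)\qquad(\eta\in\cE_{\sigma}),
\end{equation}
and $u_{\gamma}$ is supported in a compact set that depends only on $x$.

\begin{proof}[Proof of Theorem \ref{Thm PW}]
Let $F\in\PW(Z:\tau)$, and take $F_{j}$ as in Lemma \ref{Lemma division}. Say $|F_{j}(\Lambda)|\le Ce^{x|\Lambda|}$ with $x\ge1$. For $0<t\le1$ let $\gamma_{j,t}$ be the smooth $W$-invariant function on $\fj$ with
$$
\hat\gamma_{j,t}(\Lambda)=e^{t\langle\Lambda,\Lambda\rangle}F_{j}(\Lambda).
$$
In the inversion formula we shift the contour to $\Re\Lambda=X/2t$. This gives
$$
|\partial^{\alpha}\gamma_{j,t}(X)|\le C_{\alpha}\Big(\frac{1+|X|}{t}\Big)^{d_{\alpha}}\exp\Big(\frac{x^{2}+2x|X|-|X|^{2}}{4t}\Big).
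$$
For $|X|\ge4x$ the exponent is at most $-|X|^{2}/10t$. Fix $\chi\in C_{c}^{\infty}(\fj)^{W}$ equal to $1$ on the ball of radius $4x$. As $t\to0$, the function $(1-\chi)\gamma_{j,t}$ tends to zero with all its derivatives, against every exponential weight. So its transform, multiplied by any polynomial, tends to zero uniformly on every tube in $\fj_{\C}$.

Put $f_{t}=\sum_{j}(u_{j})_{\chi\gamma_{j,t}}$. These functions lie in $C_{c}^{\infty}(Z:\tau)$ and are supported in one compact set. On each tube, $\omega^{-1}\hat u_{j}$ grows at most polynomially by Proposition \ref{Prop continuation}. Therefore \eqref{eq multiplier} shows that, on $\cE_{\sigma}$, the difference
$$
\hat f_{t}(\lambda)-e^{t\langle\Lambda_{\sigma}+\lambda,\Lambda_{\sigma}+\lambda\rangle}\varsigma(\lambda)F(\lambda)
$$
tends to zero in every seminorm $\|\cdot\|_{T,d}$. By (PW2), the second term tends to $\varsigma F$ in every such seminorm. Proposition \ref{Prop estimate} now shows that $f_{t}$ converges to some $f\in C_{c}^{\infty}(Z:\tau)$. By Corollary \ref{Cor into}(i), $\cF f=F$.
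\end{proof}

\section{Supports}\label{S support}
In this section we prove Theorem \ref{Thm support}.

We first verify the statements about $Z_{h}$. Let $\varphi$ be a non-zero non-negative semi-invariant polynomial of weight $\mu$. Then $\mu$ is a rational combination of the $\mu_{i}$, and $P_{\C}$ is transitive on $\Omega_{\C}$. So $\varphi$ is a constant multiple of $\varphi^{\mu}$ on $\Omega$. This shows that $\varphi^{\mu}$ extends continuously to $Z$ for $\mu\in\fc_{Z}$. In particular every compact set lies in some $Z_{h}$, and the integral defining $\cF f(\lambda)$ converges for $\Re\lambda\in\fc+\fc_{Z}$.

Every polynomial on $Z$ is a combination of $K$-translates of $N$-fixed $A$-eigenvectors $\phi$. For such $\phi$, the function $|\phi|^{2}$ is bounded by a multiple of its average over $M$, which is a non-negative semi-invariant. So all polynomials are bounded on the closed set $Z_{h}$, and it is compact.

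\begin{proof}[Proof of Theorem \ref{Thm support}]
If $f$ is supported in $Z_{h}$, then \eqref{eq growth} is clear from the integral defining $\cF f$.

For the converse fix $\mu\in\fc_{Z}$. We only assume \eqref{eq growth} for $\lambda$ outside the zero set of a non-zero polynomial. Let $\psi\in\C[Z_{\C}]\otimes V^{*}$, and sum Lemma \ref{Lemma difference} over the open orbits. For $\lambda$ generic and sufficiently dominant, we find that
$$
M(s)=\int_{\Omega}\langle f,\psi\rangle\,\varphi^{\lambda+s\mu}\,dz
$$
is $O(e^{(h(\mu)+\epsilon)s})$ as $s\to+\infty$, for every $\epsilon>0$.

The function $M$ is the Laplace transform of a finite measure $\varrho$ on $\R$ whose support is bounded above. Namely, $\varrho$ is the image of $\langle f,\psi\rangle\varphi^{\lambda}dz$ under $\log\varphi^{\mu}$. So $M$ has exponential type on $\Re s\ge0$ and is bounded on the imaginary axis. The Phragm\'en--Lindel\"of principle, applied in two quadrants, gives $|M(s)|\le Ce^{(h(\mu)+\epsilon)\Re s}$. Hence $\varrho$ is supported in $(-\infty,h(\mu)]$.

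Let $g$ be a bounded continuous function on $[0,\infty)$ that vanishes exactly on $[0,e^{h(\mu)}]$. We have shown that
$$
\int_{\Omega}\langle f,\psi\rangle\,g(\varphi^{\mu})\,\varphi^{\lambda}\,dz=0 .
$$
This extends analytically to all $\lambda$ with $\Re\lambda\in\fc$, and then to $\lambda=0$ by dominated convergence. Polynomials are dense in the continuous functions on the support of $f$, so $f\,g(\varphi^{\mu})=0$. Thus $\varphi^{\mu}\le e^{h(\mu)}$ on the support of $f$. The support is $K$-stable, so it lies in $Z_{h}$.
\end{proof}

The following corollary is an analogue, for $K$-finite functions, of the convexity theorem of van den Ban and Schlichtkrull for symmetric spaces \cite{BS1}.

\begin{Cor}
Let $D\in\D$ have a principal symbol that does not vanish identically on $\fv$. Let $f\in C_{c}^{\infty}(Z:\tau)$. If $Df$ is supported in $Z_{h}$, then so is $f$.
\end{Cor}

\begin{proof}
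By Proposition \ref{Prop rank}(i) and \eqref{eq TD}, the polynomial $\det T_{D}$ is non-zero. By \eqref{eq DPhi}, $\cF(Df)(\lambda)=\cF f(\lambda)\circ T_{D}(\lambda)$. So $f$ satisfies \eqref{eq growth} whenever $\det T_{D}(\lambda)\ne0$. This is all that the preceding proof used.
\end{proof}

\end{document}
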